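# Mazur's finite generation conjecture at generic non-ordinary primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a geometrically simple abelian variety over a number field $F$. We prove that $A(F(\mu_{p^\infty}))$ is finitely generated under a purely local hypothesis at $p$. Over $\mathbb Q$, the hypothesis holds if $A$ has good reduction of $p$-rank $\dim A-1$ and $X^2+p$ does not divide its Frobenius polynomial. For every $F$ and $p$, it holds for a positive proportion of genus two Jacobians. We also treat $\mathbb Z_p^d$-extensions of fields in which $p$ splits completely. The proof uses no modularity, no Euler system and no hypothesis on Selmer groups.

## 1. Introduction

### Known results

Mazur [Ma] asked whether an abelian variety $A/F$ has a finitely generated group of points over the cyclotomic $\mathbb Z_p$-extension of $F$. The answer is conjectured to be yes. The main known results are these.

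* Kato [Ka] and Rohrlich [Ro] proved it for quotients of $J_1(N)$ when $F/\mathbb Q$ is abelian. For abelian surfaces, Euler systems have given conditional results [LZ].
* Mazur proved it when $A$ has good ordinary reduction above $p$ and its $p^\infty$-Selmer group over $F$ is finite.
* At non-ordinary primes, building on Perrin-Riou [PR], Im–Kim [IK] obtained growth bounds assuming that certain algebraic $p$-adic $L$-functions are nonzero. Lei–Ponsinet [LP] obtained boundedness assuming that signed Selmer groups are cotorsion, together with a condition on Coleman maps.
* Over the $\mathbb Z_p^2$-extension of an imaginary quadratic field in which $p$ splits, Lei–Sprung [LS] studied the rank bound $O(p^n)$ for elliptic curves over $\mathbb Q$. Dion–Ray [DR] proved this bound for supersingular abelian varieties under a cotorsion hypothesis and a non-vanishing hypothesis (H-large). They guessed $O(p^{(d-1)n})$ for $\mathbb Z_p^d$-extensions.

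All these results need global input on $L$-values or Selmer groups. We show that a local condition can suffice.

### New results

Let $p$ be any prime. For $\tau:F\to\overline{\mathbb Q}_p$ put $V_\tau=V_p(A\otimes_\tau\overline{\mathbb Q}_p)$. The group $G_{\mathbb Q_p}$ acts on $\bigoplus_\tau V_\tau=V_p(\mathrm{Res}_{F/\mathbb Q}A)$. Let $\mathfrak g$ be the Lie algebra of the image of inertia. Our hypothesis is:

> **(SL)** $\mathfrak g\otimes\overline{\mathbb Q}_p$ contains a subalgebra $\mathfrak s\cong\mathfrak{sl}_2$ under which $\bigoplus_\tau V_\tau\otimes\overline{\mathbb Q}_p$ is the sum of one standard two-dimensional representation and trivial representations.

The standard plane lies in a single $V_\tau\otimes\overline{\mathbb Q}_p$. If $\tau$ induces the place $v$ of a subfield of $F$, we say that (SL) holds *above $v$*.

**Theorem A.** *Let $K\subset F$ be number fields with $p$ totally split in $K$. Let $K_\infty/K$ be an abelian extension whose Galois group $\mathcal G$ is a $p$-adic Lie group, and put $F_\infty=FK_\infty$. Let $A/F$ be geometrically simple.*

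1. *If (SL) holds above a place $v$ of $K$, then an open subgroup of the inertia group $I_v\subset\mathcal G$ acts trivially on $A(F_\infty)\otimes\mathbb Q$.*
2. *If the groups $I_v$ for such $v$ generate an open subgroup of $\mathcal G$, then $A(F_\infty)$ is finitely generated.*

*In particular, taking $K=\mathbb Q$, (SL) implies that $A(F(\mu_{Mp^\infty}))$ is finitely generated for every $M\geq1$.*

The prime $p$ may ramify in $F$, and $A$ may have bad reduction above $p$.

Put $g=\dim A$. The generic non-ordinary reduction type is $p$-rank $g-1$. If $A$ has this type at a place $u$ with $F_u=\mathbb Q_p$, its Frobenius polynomial has a unique factor $X^2-a_uX+p$ with $a_u\in p\mathbb Z_p$.

**Corollary B.** *Let $A/F$ be geometrically simple with good reduction above $p$. Suppose every non-ordinary place $u\mid p$ has $F_u=\mathbb Q_p$ and $p$-rank $g-1$. Suppose that for one such place $a_u\ne0$, and $a_u^2\neq a_{u'}^2$ for all other such $u'$. Then (SL) holds above $u$, so $A(F(\mu_{Mp^\infty}))$ is finitely generated.*

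For example, let $f\in\mathbb Z[x]$ be any quintic with Galois group $S_5$ and $f\equiv x^5+x^2-1\pmod 3$. The Jacobian of $y^2=f(x)$ is geometrically simple [Z2]. The curve has $3$ points over $\mathbb F_3$ and $9$ over $\mathbb F_9$, so the Frobenius polynomial is $(X^2-3X+3)(X^2+2X+3)$. Hence the Jacobian has a finitely generated group of points over $\mathbb Q(\mu_{3^\infty})$, whatever its rank over $\mathbb Q$.

**Corollary C.** *Let $F$ be any number field and $p$ any prime. For a positive proportion of sextics $f\in\mathcal O_F[x]$, ordered by the size of their coefficients, the Jacobian of $y^2=f(x)$ has a finitely generated group of points over $F(\mu_{p^\infty})$.*

**Corollary D.** *In Theorem A let $\mathcal G\cong\mathbb Z_p^d$, and let $K_n$ be the fixed field of $\mathcal G^{p^n}$. If (SL) holds above one place that ramifies in $K_\infty$, then $\operatorname{rank}A(FK_n)=O(p^{(d-1)n})$. If it holds above every $v\mid p$, then $A(F_\infty)$ is finitely generated.*

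Section 8 gives supersingular abelian varieties, in the setting of [DR], whose rank is bounded in the whole $\mathbb Z_p^2$-tower.

We do not prove Mazur's conjecture in full. Hypothesis (SL) fails when $\mathfrak g$ is solvable, which includes ordinary reduction and the block anti-diagonal case of [LP, DR]. It also fails when $A$ comes from a proper subfield of $F$. So our results complement Kato's theorem and do not contain it.

### Method

For highly ramified $\chi$, a Mellin transform sends classes in $H^1(\mathbb Q_p,V\otimes\chi)$ to $V\otimes\mathbb C_p$, and sends Bloch–Kato classes into the Hodge–Tate filtration (§3). A linear condition on this filtration that holds for many $\chi$ is forced to be invariant under inertia (§4). Differentiating it gives a quadratic relation between logarithms of points (§5). Under (SL), this relation contradicts transcendence theory (§§6–7).

The transform is Colmez's push-forward [Co] along the logarithm. We construct it with Berger's connection in order to prove that it is overconvergent. The valuation estimate in §5 is a form of a result of Monsky [Mo], and §6 is a variant of a theorem of Waldschmidt [Wa].

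## 2. Background on $(\varphi,\Gamma)$-modules

Write $C=\mathbb C_p$, $\operatorname{ord}p=1$, $k_n=\mathbb Q_p(\mu_{p^n})$, $\Gamma=\mathbb Z_p^\times$ and $\Gamma_n=1+p^n\mathbb Z_p$. We identify $\Gamma$ with the inertia subgroup of $G_{\mathbb Q_p}^{\rm ab}$, and $a\in\Gamma$ acts as $\sigma_a$. Fix $e\ge2$ and the generator $\gamma=\sigma_{\exp(p^e)}$ of $\Gamma_e$.

Let $\mathcal O_{\mathcal E}$ be the $p$-adic completion of $\mathbb Z_p((\pi))$, let $\mathcal E=\mathcal O_{\mathcal E}[1/p]$, and let $\mathcal E^\dagger$ be its overconvergent subfield. Put
$$[c]=(1+\pi)^c,\qquad t=\log(1+\pi),\qquad s_n=\frac1{p^{n-1}(p-1)}.$$
Let $J_n$ be the annulus $s_{n+1}\le\operatorname{ord}\pi\le s_n$. A representation $U$ of $G_{\mathbb Q_p}$ has $(\varphi,\Gamma)$-modules $D(U)$, $D^\dagger(U)$ and $D_{\rm rig}(U)$ over $\mathcal E$, $\mathcal E^\dagger$ and the Robba ring.

Let $B/\mathbb Q_p$ be an abelian variety, and put $T=T_pB$, $V=V_pB$ and $\mathcal D=D_{\rm rig}(V)$. Put $\Omega=\mathrm{Fil}^0D_{\rm dR}(V)$ and $\mathfrak t=D_{\rm dR}(V)/\Omega=\operatorname{Lie}B$. By [BK], $\ker\exp^*=\operatorname{im}\exp$, and the Bloch–Kato logarithm of a Kummer class is the logarithm of the point.

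By [CC1], $D(T)$ has a basis in $D^\dagger(V)$. Let $\mathsf P$ be the matrix of $\varphi$ in this basis, and let $\|\cdot\|_n$ be the supremum norm of the coordinates on $J_n$. Put
$$\mathcal A_r=\Big\{\sum a_j\pi^j\in\mathcal O_{\mathcal E}:\ \operatorname{ord}a_j+jr\ge0\text{ for all }j\Big\}.$$
Fix a small $r>0$ and an integer $b$ such that $\mathsf P^{\pm1}$ has entries in $\pi^{-b}\mathcal A_{r/p}$. Fix a sufficiently large $n_0\ge e$ with $s_{n_0}<r/p$. Unless stated otherwise, sections are taken over $0<\operatorname{ord}\pi\le s_{n_0}$.

We use two groups of standard facts.

**(F1) Localisation** [Be; Na, §§2–3]. There is a $(\varphi,\Gamma)$-module $N$ with $tN\subset\mathcal D\subset N$. It is stable under $\partial=\nabla/t$, where $\nabla$ is the infinitesimal action of $\Gamma$. For $n\ge n_0$ there are maps $\iota_n:N\to k_n[[t]]\otimes D_{\rm dR}(V)$, semilinear for $1+\pi\mapsto\zeta_{p^n}\exp(t/p^n)$. They satisfy $\iota_n\psi=p^{-1}\mathrm{Tr}_{k_{n+1}/k_n}\iota_{n+1}$.

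For $\zeta$ of order $p^n$, let $\iota_\zeta$ be $\iota_n$ followed by $\zeta_{p^n}\mapsto\zeta$, and let $z(\zeta)$ be the constant term of $\iota_\zeta z$. Then
$$(\sigma_az)(\zeta)=z(\zeta^a),\qquad(\varphi z)(\zeta)=z(\zeta^p).$$
A section $z$ of $N$ lies in $\mathcal D$ if and only if all $z(\zeta)$ lie in $\overline{\mathbb Q}_p\otimes\Omega$. For $z\in\mathcal D$ put
$$\mathrm{ev}_\zeta z=\big(z(\zeta),\ \text{coefficient of $t$ in $\iota_\zeta z$ modulo }\Omega\big)\in\overline{\mathbb Q}_p\otimes(\Omega\oplus\mathfrak t).$$
This identifies the fibre of $\mathcal D$ at $\zeta$, over $C$, with the Hodge–Tate decomposition of $V\otimes C$. The corresponding identification for arbitrary de Rham representations is functorial and compatible with tensor products.

**(F2) Exponentials** [CC2, §II and Thm. IV.2.1; Na, §2]. Let $U$ be de Rham. Then $H^1(k_e,U)$ is computed by the Koszul complex of $(\gamma-1,\psi-1)$ on $D_{\rm rig}(U)$. For $z\in D(U)^{\psi=1}$, let $h(z)$ be the class of $(z,0)$. Up to nonzero normalising constants:

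* $\exp^*h(z)$ is the constant term of $p^{-n}\mathrm{Tr}_{k_n/k_e}\iota_nz$, for $n\gg0$.
* For $x\in k_e\otimes D_{\rm dR}(U)$ there is $\tilde x\in D_{\rm rig}(U)[1/t]$ with $\iota_n\tilde x-x\in\mathrm{Fil}^0$ for all $n\gg0$, and $\exp x$ is the class of $((\gamma-1)\tilde x,(\psi-1)\tilde x)$.

## 3. An overconvergent Mellin transform

**Proposition 3.1.** *There are an integer $n_1$ and a continuous linear map $\mathcal M$, from $N$ to its sections over $0<\operatorname{ord}\pi\le s_{n_1-e}$, with the following properties.*

(a) $\mathcal M\gamma=(1+\pi)\mathcal M$.

(b) *If $\zeta$ has order $p^n$ with $n\ge n_1$, there is $G(\zeta)\neq0$ such that, for all $z$,*
$$S_\zeta(z):=\sum_{c\in\Gamma_e/\Gamma_n}\zeta^{-\log c}z(\zeta^c)=G(\zeta)\,(\mathcal Mz)(\zeta^{p^e}).$$

(c) *For $z\in\mathcal D$ we have $\mathcal Mz\in\mathcal D$ and $\|\mathcal Mz\|_{n-e}\ll\|z\|_n$, uniformly in $z$ and $n\ge n_1$.*

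*Proof.* **Operators on a fixed annulus.** The operators $t$ and $\partial$ are bounded on the Banach space $N(J_{n_0})$, and on the sections over each boundary circle. Write $\ell_m(x)=p^{-m}\log(1+p^mx)=x+h_m(x)$. Since $\|h_m(\partial)\|\to0$, the series
$$E_m=\sum_{k\ge0}\frac{t^k}{k!}\,h_m(\partial)^k$$
converges for large $m$. The operator $E_m-1$ maps $N$ into $tN\subset\mathcal D$, with norm tending to zero. So $E_m$ preserves $\mathcal D$ and is uniformly bounded there.

We claim that, for large $m$,
$$E_m\varphi=\varphi E_{m+1},\qquad E_m[c]\sigma_{1+p^mc}=[\ell_m(c)]E_m\quad(c\in\mathbb Z_p).\tag{1}$$
The first identity is between the two boundary circles. It follows from $\partial\varphi=p\varphi\partial$ and $\varphi(t)=pt$.

For the second, $\partial t=t\partial+1$ gives $E_mt=tE_m\ell_m'(\partial)$, that is,
$$E_m(t+p^m\nabla)=tE_m.$$
Now $1+p^mc\mapsto[c]\sigma_{1+p^mc}$ and $1+p^mc\mapsto[\ell_m(c)]$ are locally analytic representations of $\Gamma_m$, with infinitesimal generators $t+p^m\nabla$ and $t$. So the identity holds for $c$ near $0$. After left multiplication by $[-c]$ it reads
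$$\Big(\sum_k\frac{t^k}{k!}h_m(\partial+c)^k\Big)\exp\big(\log(1+p^mc)\nabla\big)=\exp\big(h_m(c)t\big)E_m.$$
For large $m$, both sides are power series in $c$ converging on all of $\mathbb Z_p$. This proves (1).

**Definition of $\mathcal M$.** For large $n$ put $m=n-n_0$. Then
$$N(J_n)=\bigoplus_{a\bmod p^m}[a]\varphi^mN(J_{n_0}).$$
Let $\mathcal M$ kill the summands with $a\notin\Gamma_e$. For $a\in\Gamma_e$ set
$$\mathcal M\big(\sigma_a([1]\varphi^mw)\big)=[p^{-e}\log a]\,\varphi^{m-e}(E_mw)\in N(J_{n-e}).\tag{2}$$
For $a=1+p^mc$ we have $\sigma_a([1]\varphi^mw)=[1]\varphi^m([c]\sigma_aw)$. So the second identity in (1) shows that (2) is independent of the representative $a$. The first shows that the definitions on $J_n$ and $J_{n+1}$ agree on their common circle. The maps therefore glue, and (a) is clear from (2).

**Proof of (b).** We have
$$S_\zeta([a]\varphi^mw)=\sum_c\zeta^{ac-\log c}\,w(\zeta^{cp^m}),$$
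and the last factor depends only on $c\bmod p^{n_0}$. Put $j=\lceil n/2\rceil+1$. For $u\in p^j\mathbb Z_p$ we have $\log(1+u)\equiv u\pmod{p^n}$. Hence the sum over a coset $c\Gamma_j$ vanishes unless $ac\equiv1\pmod{p^{n-j}}$.

For large $n$, the total is therefore zero if $a\notin\Gamma_e$. Otherwise it equals
$$G(\zeta)\,\zeta^{\log a}\,w(\zeta^{p^m/a}),\qquad G(\zeta)=\sum_{c\in\Gamma_e/\Gamma_n}\zeta^{c-\log c}.$$
This agrees with (2), because $E_m\equiv1\pmod t$. By the same cancellation, $G(\zeta)$ is the Gauss sum of any extension of $c\mapsto\zeta^{-\log c}$ to $(\mathbb Z/p^n)^\times$. Such a character is primitive, so $G(\zeta)\ne0$.

**Proof of (c).** Formula (2) preserves $\mathcal D$, and the $\sigma_a$ and $E_m$ are uniformly bounded on $\mathcal D(J_{n_0})$. So it suffices to prove that, uniformly in $m$,
$$\Big\|\sum_{0\le a<p^m}[a]\varphi^mw_a\Big\|_{n_0+m}\asymp\max_a\|w_a\|_{n_0}.$$
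Consider scalar functions first. For each Gauss norm on $J_{n_0+m}$, the dominant term of $\varphi^m(\pi)$ is $\pi^{p^m}$. So the $\pi^j$ with $0\le j<p^m$ are orthogonal over the image of $\varphi^m$. Their norms lie in $[p^{-s_{n_0}},1]$, and they have the same $\mathbb Z_p$-span as the $[a]$. This proves the scalar case.

For $\mathcal D$, the matrix of $\varphi^m$ is $\mathsf P\varphi(\mathsf P)\cdots\varphi^{m-1}(\mathsf P)$. On $J_{n_0+m}$, both it and its inverse have norm at most $p^{b\sum_{j\ge n_0}s_j}$, which is independent of $m$. ∎

Let $\chi:G_{\mathbb Q_p}\to L^\times$ have finite order, with $L\subset\overline{\mathbb Q}_p$ finite over $\mathbb Q_p$. Then $D(V\otimes\chi)=D(V)\otimes L\varepsilon$, where $\sigma_a\varepsilon=\chi(a)\varepsilon$ and $\varphi\varepsilon\in L^\times\varepsilon$. We embed the $L$-line $D_{\rm dR}(\chi)\subset\overline{\mathbb Q}_p\otimes L$ in $\overline{\mathbb Q}_p$ by multiplication. Then $\exp^*$ and $\log$ for $V\otimes\chi$ take values in $\overline{\mathbb Q}_p\otimes\Omega$ and $\overline{\mathbb Q}_p\otimes\mathfrak t$.

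**Proposition 3.2.** *Let $\chi$ have conductor $p^n$ with $n\ge n_1$, and put $\eta=\chi(\gamma)^{-1}$. There are constants $c_\chi,c'_\chi\neq0$ with the following property. Suppose $z\varepsilon\in D(V\otimes\chi)^{\psi=1}$ and $h(z\varepsilon)$ is the restriction of $x\in H^1(\mathbb Q_p,V\otimes\chi)$. Then:*

1. *the $\Omega$-component of $\mathrm{ev}_\eta\mathcal Mz$ is $c_\chi\exp^*x$;*
2. *if $\exp^*x=0$, then $\mathrm{ev}_\eta\mathcal Mz=(0,c'_\chi\log x)$.*

*Proof.* Choose $\zeta$ with $\zeta^{p^e}=\eta$. It has order $p^n$, and $\chi(c)=\zeta^{-\log c}$ on $\Gamma_e$. A generator of $D_{\rm dR}(\chi)$ is $\iota_n\varepsilon$ times a unit of $k_n\otimes L$.

Since $\psi$ enlarges annuli, any section fixed by $\psi$ extends to $0<\operatorname{ord}\pi\le s_{n_0}$. Its localisations are compatible under normalised traces. So the first formula in (F2) may be evaluated at level $n$. Applying $\zeta_{p^n}\mapsto\zeta$ shows that $S_\zeta(z)$ is a fixed nonzero multiple of $\exp^*x$. Proposition 3.1(b) gives the first assertion.

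Suppose $\exp^*x=0$. Then $(z\varepsilon,0)$ differs by a coboundary from the cocycle that (F2) attaches to $\log x$. Absorbing this coboundary into $\tilde x$, we obtain $y\in N\otimes L$ with
$$\psi(y\varepsilon)=y\varepsilon,\qquad z=(\chi(\gamma)\gamma-1)y.$$
Moreover $\iota_j(y\varepsilon)$ is congruent modulo $\mathrm{Fil}^0$ to a fixed nonzero multiple of $\log x$. This holds for $j\gg0$, hence for $j=n$ by taking traces.

Since $\log x$ is $\Gamma$-invariant, $S_\zeta(y)\equiv p^{n-e}y(\zeta)$ modulo $\Omega$, and this is a fixed nonzero multiple of $\log x$. Finally $\mathcal Mz=(\eta^{-1}(1+\pi)-1)\mathcal My$, and $\iota_\eta$ sends the first factor to $t/p^{n-e}+O(t^2)$. Apply Proposition 3.1(b) to $y$. ∎

**Lemma 3.3.** *Let $R=\mathcal O[[Y_1,\dots,Y_d]]$, where $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$. Let $\kappa:G_{\mathbb Q_p}\to R^\times$ be a continuous character having a specialisation of finite order, and let $x\in H^1(\mathbb Q_p,T\otimes R(\kappa))$. After multiplying $x$ by a nonzero element of $R$, there is a series*
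$$\mathbf z=\sum_\nu z_\nu Y^\nu,\qquad z_\nu\in D^\dagger(V)\otimes\mathcal O,\qquad\sup_{\nu,\ n\ge n_0}\|z_\nu\|_n<\infty,$$
*such that, at each finite order specialisation $\chi$, the element $\mathbf z_\chi\varepsilon$ is fixed by $\psi$ and $h(\mathbf z_\chi\varepsilon)=\operatorname{res}x_\chi$.*

*Proof.* Let $\mathfrak m$ be the maximal ideal of $R$, and put $D_R=\varprojlim D(T\otimes R(\kappa)/\mathfrak m^j)=D(T)\widehat\otimes R\varepsilon$. The limit of the descent sequences [CC2, §§I–II] is
$$0\to(D_R^{\psi=1})_{\Gamma_e}\to H^1(k_e,T\otimes R(\kappa))\to(D_R/(\psi-1))^{\Gamma_e}\to0.$$
By local duality, $D_R/(\psi-1)$ is finitely generated over $R$. Its invariants have the same rank as its coinvariants $H^2(k_e,T\otimes R(\kappa))$. This rank is zero: at a finite order specialisation $H^2(k_e,V\otimes\chi)=0$, because $B^\vee$ has finite torsion over $p$-adic fields. So a nonzero multiple of $\operatorname{res}x$ comes from some $\mathbf z\varepsilon\in D_R^{\psi=1}$.

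Let $\Lambda$ be the $\mathcal A_r$-span of our basis of $D(T)$. For small $r$, the element $\varphi(\pi)/\pi^p$ is a unit of $\mathcal A_{r/p}$, and $\psi(\mathcal A_{r/p})\subset\pi^{-1}\mathcal A_r$. Hence
$$\psi(\pi^{-pk}\Lambda)\subset\pi^{-k-b-1}\Lambda.$$
Thus there is a fixed $k'$ such that, modulo any power of $p$, the $\psi$-iterates of any element eventually lie in $\pi^{-k'}\Lambda$.

Now $\psi\mathbf z$ is a unit of $R$ times $\mathbf z$. Working modulo each $\mathfrak m^j$, we find that every $z_\nu$ lies in the $p$-adic closure of $\pi^{-k'}\Lambda\otimes\mathcal O$. This module is closed, and the norms $\|\cdot\|_n$ are uniformly bounded on it. ∎

## 4. Rigidity of $\Gamma$-stable subspaces

**Lemma 4.1.** *Let $U$ be a representation of $G_{\mathbb Q_p}$, and let $\mathfrak u\subset\operatorname{End}U$ be the Lie algebra of the image of inertia. Any $\mathcal E$-subspace $W\subset D(U)$ that is stable under an open subgroup of $\Gamma$ is stable under $D(\mathfrak u)\subset\operatorname{End}D(U)$.*

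No stability under $\varphi$ is assumed.

*Proof.* Let $\widetilde{\mathbf A}$ be the Witt ring of $C^\flat$, and put $\widetilde{\mathbf B}=\widetilde{\mathbf A}[1/p]$. The subspace $W\otimes\widetilde{\mathbf B}$ of $D(U)\otimes\widetilde{\mathbf B}=U\otimes\widetilde{\mathbf B}$ is stable under an open subgroup $G'$ of $G_{\mathbb Q_p}$. Choose a stable lattice $U_0\subset U$. Since $\widetilde{\mathbf A}$ is a discrete valuation ring, after reordering a basis of $U_0$ this subspace is the graph of a matrix $Z$ over $\widetilde{\mathbf A}$.

For each $n$, an open subgroup of $G'$ acts trivially on $U_0/p^n$, and therefore fixes $Z\bmod p^n$. An element of $C^\flat$ fixed by an open subgroup lies in $\overline{\mathbb F}_p$. Indeed, it is a compatible system of $p$-power roots inside one finite extension of $\mathbb Q_p$.

So $Z$ has entries in the completion $\breve{\mathbb Q}_p$ of $\mathbb Q_p^{\rm ur}$, and $W\otimes\widetilde{\mathbf B}$ descends to a subspace of $U\otimes\breve{\mathbb Q}_p$. An open subgroup of inertia preserves that subspace and acts linearly, so $\mathfrak u$ preserves it. The lemma follows from $\mathfrak u\otimes\widetilde{\mathbf B}=D(\mathfrak u)\otimes\widetilde{\mathbf B}$. ∎

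## 5. A quadratic relation between logarithms

Let $K_\infty/K$ be as in Theorem A, and let $B/K$ be any abelian variety, with $T=T_pB$ and $V=V_pB$. For $w\mid p$, let $V_w$ be the restriction of $V$ to $G_{K_w}=G_{\mathbb Q_p}$. Let $\mathfrak g$ be the Lie algebra of inertia acting on $\bigoplus_wV_w$.

Fix $v\mid p$ and put $\mathfrak a=\mathfrak g\cap\operatorname{End}V_v$. This is a $G_{\mathbb Q_p}$-subrepresentation of $\operatorname{End}V_v$. We view $\mathfrak t_v\otimes C$ as the weight one part of $V_v\otimes C$, and likewise for $B^\vee$.

**Theorem 5.1.** *Let $\chi$ be a finite order character of $\mathcal G$ whose conductor at $v$ is sufficiently large. Let $P$ lie in the $\chi^{-1}$-eigenspace of $B(K_\infty)\otimes\overline{\mathbb Q}_p$, and $Q$ in the $\chi$-eigenspace of $B^\vee(K_\infty)\otimes\overline{\mathbb Q}_p$. Then, for the Weil pairing,*
$$\langle\xi\log_vP,\ \log_vQ\rangle=0\qquad\text{for all }\xi\in\mathfrak a\otimes C.$$

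*Proof.* Suppose there are counterexamples $\chi_i$ whose conductors at $v$ tend to infinity. Fix a non-principal ultrafilter on the indices. Limits and the words "almost all" refer to it.

**Step 1: a ring of functions on the $\chi_i$.** Let $\mathcal G_0$ consist of the $\delta\in\mathcal G$ for which $\chi_i(\delta)$ is almost always constant. It contains the torsion of $\mathcal G$, and modulo torsion it is a saturated $\mathbb Z_p$-submodule. So $\mathcal G=\mathcal G_0\times\mathcal G_1$ with $\mathcal G_1\cong\mathbb Z_p^d$. Almost all $\chi_i$ restrict to one character $\chi_0$ of $\mathcal G_0$. For $1\neq\delta\in\mathcal G_1$, the order of $\chi_i(\delta)$ tends to infinity.

Put $\mathcal O=\mathbb Z_p[\chi_0]$, with uniformiser $\varpi$ and fraction field $L_0$. Put $R=\mathcal O[[\mathcal G_1]]$. Let $\kappa:\mathcal G\to R^\times$ be $\chi_0$ times the tautological character of $\mathcal G_1$.

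There is a basis $\delta_1,\dots,\delta_d$ of $\mathcal G_1$ such that $\epsilon_l=\operatorname{ord}(\chi_i(\delta_l)-1)$ satisfies
$$\epsilon_l/\epsilon_{l+1}\to0,\qquad\epsilon_d\to0.$$
To see this, write $\chi_i|_{\mathcal G_1}=\zeta_i^{\alpha_i}$ with $\alpha_i:\mathcal G_1\to\mathbb Z_p$ surjective, and put $\alpha=\lim\alpha_i$. Choose $\delta_1$ with $\alpha(\delta_1)=1$, and repeat inside $\ker\alpha$. Put $Y_l=\delta_l-1$.

Let $f\in R\setminus\varpi R$. Among its monomials with unit coefficient, take the lexicographically least, comparing exponents of $Y_d$ first. It has strictly smaller valuation than all the others once the ratios $\epsilon_l/\epsilon_{l+1}$ are small enough. This gives two facts.

* (i) $\operatorname{ord}f(\chi_i)\to0$.
* (ii) For large $k$, the substitution $\delta_l\mapsto(1+\pi)^{p^{lk}}$ sends $f$ to a series that is nonzero modulo $\varpi$.

Choose $e$ so large that the image $\gamma_w\in\mathcal G$ of $\gamma$ satisfies $\kappa(\gamma_w)\in\mathcal G_1$ for every $w\mid p$. Put
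$$X_w=\kappa(\gamma_w)^{-1}-1,\qquad\mathcal S=\{w:X_w\ne0\},\qquad\Delta=\prod_{w\in\mathcal S}X_w.$$
Then $v\in\mathcal S$ and $\Delta\notin\varpi R$. Inside $\widehat{R[1/\Delta]}[1/p]$, where the completion is $p$-adic, consider the domain
$$R^\dagger=\Big\{\sum_{j\ge0}p^{j-c}f_j\Delta^{-c(j+1)}:\ f_j\in R,\ c\in\mathbb Z_{\geq0}\Big\}.$$
Each such series converges at almost all $\chi_i$. By truncating and using (i), we see that its values are almost all zero if it represents $0$, and almost all nonzero otherwise.

Let $a\in\Gamma$ act $\mathcal O$-linearly on $R^\dagger$ through $\delta\mapsto\delta^a$. For $a$ in the open subgroup $\Gamma'=\mathrm{Gal}(L_0(\mu_{p^\infty})/L_0)$, this is compatible with the Galois action on values. For $w\in\mathcal S$, the substitution $\pi\mapsto X_w$ is an equivariant map $\mathcal E^\dagger\to R^\dagger$.

By (ii), each nonzero element of $R^\dagger$ has nonzero image under an equivariant homomorphism $\rho:R^\dagger\to\mathcal E\otimes L_0$ that sends $\mathcal G_1$ into $(1+\pi)^{\mathbb Z_p}$.

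**Step 2: interpolating global classes.** Let $G_\Sigma$ be the Galois group of the maximal extension of $K$ unramified outside a suitable finite set $\Sigma$. The $R$-modules $H^j(G_\Sigma,T\otimes R(\kappa))$ are finitely generated, and $R$ is regular. By generic freeness and the base change spectral sequence, there are classes $x_1,\dots,x_m$ in degree one whose specialisations span $H^1(G_\Sigma,V\otimes\chi_i)$ for almost all $i$. By (i), we may multiply them by nonzero elements of $R$. So we may assume that Lemma 3.3 gives series $\mathbf z_{j,w}$ for all $j$ and all $w\mid p$.

Define
$$\mathbf D=\bigoplus_{w\in\mathcal S}R^\dagger\otimes_{\pi\mapsto X_w}D^\dagger(V_w)\ \oplus\ \bigoplus_{w\notin\mathcal S}R^\dagger\otimes_{\mathbb Q_p}(k_e\otimes\Omega_w).$$
The group $\Gamma'$ acts diagonally on the first summands, and only through $R^\dagger$ on the others. Evaluation at $\chi_i$, using $\mathrm{ev}_{\chi_i(\gamma_w)^{-1}}$ at $w\in\mathcal S$, sends $\omega\in\mathbf D$ to a vector $\omega(\chi_i)$ in
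$$\mathbf E=\overline{\mathbb Q}_p\otimes\Big(\bigoplus_{w\in\mathcal S}(\Omega_w\oplus\mathfrak t_w)\oplus\bigoplus_{w\notin\mathcal S}k_e\otimes\Omega_w\Big).$$
Let $q$ be the projection of $\mathbf E$ that kills the $\mathfrak t_w$. By (F1),
$$q\big((\sigma_a\omega)(\chi_i)\big)=\sigma_a\big(q(\omega(\chi_i))\big)\qquad(a\in\Gamma').\tag{3}$$

Define $\omega_j\in\mathbf D$ as follows.

* At $w\in\mathcal S$, apply $\mathcal M$ to each coefficient of $\mathbf z_{j,w}$ and put $\pi=X_w$. By Proposition 3.1(c), the coordinates before substitution are Laurent series $\sum a_l\pi^l$ with $a_l\in R[1/p]$ bounded, and with $\operatorname{ord}a_l$ growing at least linearly as $l\to-\infty$. So the substitution lands in $R^\dagger$.
* At $w\notin\mathcal S$, take the constant term of $\mathrm{Tr}_{k_{n_0}/k_e}\iota_{n_0}\mathbf z_{j,w}$.

Consider a global class $x=\sum c_jx_j(\chi_i)$ and the vector $y=\sum c_j\omega_j(\chi_i)$. By Proposition 3.2 and (F2), the $w$-component of $q(y)$ is $\exp_w^*x$ times a nonzero constant depending only on $w$ and $i$. If $\exp_v^*x=0$, the $v$-component of $y$ is a nonzero multiple of $\log_vx$.

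Let $M_i\subset\mathbf E$ be the span of the $\omega_j(\chi_i)$. Let $s$ be the value of $\dim q(M_i)$ for almost all $i$.

**Step 3: invariance under inertia.** Put
$$\mathcal I=\Big\{\omega\in\textstyle\bigwedge^{s+1}\mathbf D:\ (\bigwedge^{s+1}q)(\omega(\chi_i))=0\text{ for almost all }i\Big\}.$$
This submodule contains every wedge of $s+1$ of the $\omega_j$. It is saturated by Step 1, and $\Gamma'$-stable by (3). We claim that it is stable under each $\xi\in D^\dagger(\mathfrak a)$, acting as a derivation.

Choose $f_1,\dots,f_l\in\mathcal I$ forming a basis over $\operatorname{Frac}R^\dagger$. If $f\in\mathcal I$ and $\xi f\notin\mathcal I$, then $\xi f,f_1,\dots,f_l$ are linearly independent. By Step 1, they remain independent after applying some $\rho$. The span of $\rho(\mathcal I)$ then has basis $\rho(f_1),\dots,\rho(f_l)$. It is $\Gamma'$-stable but not $\xi$-stable.

For $w\in\mathcal S$, the composite $\mathcal E^\dagger\to R^\dagger\to\mathcal E\otimes L_0$ has the form $\varphi^k\sigma_a$. The operator $\varphi^k\sigma_a$ identifies the pullback of $D(V_w)$ along this map with $D(V_w)$. This identification is $\Gamma$-equivariant and respects $D(\mathfrak a)$.

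Hence $\rho^*\mathbf D\cong D(U)\otimes L_0$, where $U$ is the sum of the $V_w$ for $w\in\mathcal S$ and a trivial representation. The inertial Lie algebra of $U$ contains $\mathfrak a$. This contradicts Lemma 4.1 for $(\bigwedge^{s+1}U)\otimes L_0$, and proves the claim.

**Step 4: reciprocity.** Let $\xi$ run through a basis of $D^\dagger(\mathfrak a)$. For almost all $i$, its values $\xi_i$ span $\mathfrak a\otimes C$, and Step 3 gives
$$(\textstyle\bigwedge^{s+1}q)\big(\xi_i(y_0\wedge\dots\wedge y_s)\big)=0\qquad\text{for all }y_0,\dots,y_s\in M_i.$$
Fix such an $i$, with its points $P,Q$. Let $y_0$ correspond to the Kummer class of $P$, so that $q(y_0)=0$. Choose $y_1,\dots,y_s$ mapping to a basis of $q(M_i)$. The relation becomes
$$q(\xi_iy_0)\wedge q(y_1)\wedge\dots\wedge q(y_s)=0,$$
so $q(\xi_iy_0)\in q(M_i)$.

There is therefore a class $x'\in H^1(G_\Sigma,V\otimes\chi_i)\otimes\overline{\mathbb Q}_p$ such that $\exp_w^*x'=0$ for $w\neq v$, and $\exp_v^*x'$ is the $\Omega_v$-component of $\xi_i\log_vP$.

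The local Tate pairings of $x'$ with the Kummer class of $Q$ sum to zero. Away from $p$, that Kummer class is locally zero. At $w\mid p$, the pairing is $\langle\exp_w^*x',\log_wQ\rangle$. Since the weight one parts for $B$ and $B^\vee$ are orthogonal, we get $\langle\xi_i\log_vP,\log_vQ\rangle=0$. So $\chi_i$ is not a counterexample. ∎

## 6. A transcendence lemma

**Lemma 6.1.** *Let $B$ be an abelian variety of dimension $d$ over $\overline{\mathbb Q}\subset C$. Let $\lambda$ be a linear form on $\operatorname{Lie}B\otimes C$ that is nonzero on the Lie algebra of every nonzero abelian subvariety. Then the kernel of $\lambda\circ\log$ on $B(\overline{\mathbb Q})$ has rank at most $2d^3$.*

*Proof.* We use induction on $d$ and Laurent's method of interpolation determinants. For $d=1$ the kernel is torsion.

Let $d\ge2$, and let $P_1,\dots,P_l$ be independent points of the kernel, with $l'=l-2(d-1)^3>0$. By induction, they generate a group of rank at least $l'$ modulo any proper abelian subvariety.

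Fix a projective embedding by a symmetric line bundle, and affine coordinates near $0$. On a small ball in $\ker\lambda$, rescaled to $\mathcal O_C^{d-1}$, we may assume that these coordinates are power series with integral coefficients. After replacing the $P_j$ by multiples, they correspond to points of $p\mathcal O_C^{d-1}$.

Put $\Xi(H)=\{\sum n_jP_j:0\le n_j\le H\}$. Philippon's zero estimate [Ph] says the following. If a form of degree $D$ vanishes on $\Xi(dH)$ but not on $B$, then $\Xi(H)$ has $O(D^d)$ classes modulo some proper abelian subvariety. For a suitable $H\asymp D^{d/l'}$, this is impossible.

So there are $n\asymp D^d$ monomials $f_a$ of degree at most $D$ in the affine coordinates, and $n$ points $Q_j\in\Xi(dH)$, with $\delta=\det(f_a(Q_j))\ne0$.

The points lie in a fixed number field and have height $O(H^2)$. The product formula gives $\operatorname{ord}\delta\ll nDH^2$. On the other hand, expand the $f_a$ as power series in $d-1$ variables. Only sets of $n$ distinct monomials contribute to the determinant, so $\operatorname{ord}\delta\gg n^{1+1/(d-1)}$.

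Letting $D\to\infty$ gives $d/(d-1)\le1+2d/l'$. Thus $l'\le2d(d-1)$, and $l\le2d^3$. ∎

## 7. Proof of Theorem A

Put $B=\mathrm{Res}_{F/K}A$, so that the algebras $\mathfrak g$ of §1 and §5 coincide. A polarisation of $A$ gives a symplectic form on $V_v$. The $V_\tau$ are mutually orthogonal, and $\mathfrak t_C=\mathfrak t_v\otimes C$ is Lagrangian.

**Choice of a plane.** Consider all subalgebras $\mathfrak s$ as in (SL) above $v$. They lie in $\mathfrak a\otimes\overline{\mathbb Q}_p$. The sum of their planes is stable under the Galois actions on $V_v$ and on the coefficients. So it equals $V'\otimes\overline{\mathbb Q}_p$ for a nonzero subrepresentation $V'$.

If all these planes lay in $\mathfrak t_C$, then $V'(-1)$ would have only the Hodge–Tate weight $0$. By Sen [Se], inertia would act on it through a finite quotient. Then $\mathfrak g$ would act on $V'$ by scalars, which is absurd.

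So we may choose $\mathfrak s$, with plane $\Pi\subset V_\tau\otimes\overline{\mathbb Q}_p$, and a vector $u\in\Pi\setminus\mathfrak t_C$. Using $\tau$, regard $F\subset\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$.

Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, it preserves the symplectic form. Thus $\Pi$ is nondegenerate and $\mathfrak s=\mathfrak{sp}(\Pi)$. In particular, $\xi_u:x\mapsto\langle x,u\rangle u$ lies in $\mathfrak a\otimes C$.

The division algebra $\mathbb E=\operatorname{End}^0(A_{\overline{\mathbb Q}})$ commutes with $\mathfrak s$. It therefore acts on $\Pi$ through an embedding $\theta:\mathbb E\to\overline{\mathbb Q}$. As $\Pi$ is nondegenerate, the Rosati involution is trivial. So $\mathbb E$ is a totally real field.

**A product relation.** Choose a finite extension $k/\mathbb Q_p$ containing $F$ and $\theta(\mathbb E)$, over which $u$ and all endomorphisms of $A$ are defined. Enlarge it so that the Zariski closure $\mathbf H$ of the image of $G_k$ on $V_v$ is connected. Let $W$ be the $C$-span of $\mathbf H(C)u$.

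The forms $\langle\cdot,u'\rangle$ with $u'\in W$ make up a nonzero subspace of $\mathfrak t_v^*\otimes C$, stable under the semilinear action of $G_k$. Since $C^{G_k}=k$, this subspace contains a nonzero form $\lambda$ defined over $k$. This form factors through $\operatorname{Lie}A\otimes_{F,\tau}C$, and $\lambda\circ a=\theta(a)\lambda$ for $a\in\mathbb E$.

Let $P,Q$ be as in Theorem 5.1, identifying $B^\vee$ with $B$ up to isogeny. Since $\mathbf H$ normalises $\mathfrak a$, that theorem gives
$$\langle\log_vP,hu\rangle\,\langle hu,\log_vQ\rangle=0\qquad\text{for all }h\in\mathbf H(C).$$
As $\mathbf H$ is irreducible, one factor vanishes identically. Hence
$$\lambda(\log_vP)\,\lambda(\log_vQ)=0.\tag{4}$$

**Applying the transcendence lemma.** Put $Y=A(\overline{\mathbb Q})_{\mathbb Q}\otimes_{\mathbb E,\theta}\overline{\mathbb Q}$, and define $\ell:Y\to C$ by $\ell(P\otimes c)=c\lambda(\log P)$. There is a surjection $B(K_\infty)=A(F\otimes_KK_\infty)\to A(F_\infty)$. Let $Y_\chi\subset Y$ be the image of the $\chi$-eigenspace of $B(K_\infty)\otimes\overline{\mathbb Q}$.

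The space $A(F_\infty)_{\mathbb Q}$ injects into $\sum_\chi Y_\chi$. So part (1) follows if $Y_\chi=0$ whenever the conductor of $\chi$ at $v$ is large.

Suppose not. Since $\mathbb E$ is totally real, complex conjugation of the coefficients exchanges $Y_\chi$ and $Y_{\chi^{-1}}$. By (4), there are therefore characters $\chi$ of arbitrarily large order with
$$Y_\chi\neq0,\qquad\ell(Y_\chi)=0.$$
For $\sigma\in G_k$ we have $\sigma\ell(P\otimes c)=\ell(\sigma P\otimes\sigma c)$. So $\ell$ also kills $Y_{\sigma\circ\chi}$.

All characters of $\mathcal G$ take values in one group $\mu_{Mp^\infty}$, and $G_k$ has open image in $\mathrm{Gal}(\mathbb Q(\mu_{Mp^\infty})/\mathbb Q)$. Hence there is a number field $\Phi\supset\theta(\mathbb E)$, independent of $\chi$, such that $\ell$ kills
$$Y'=\sum_{\sigma\in G_\Phi}Y_{\sigma\circ\chi}.$$
This space is defined over $\Phi$, and its summands are nonzero. A fixed open subgroup of $G_F$, acting on points, acts on the summands through the characters $\sigma\circ\chi$. The number of distinct restrictions of these characters tends to infinity with the order of $\chi$. So $\dim Y'$ is unbounded, and $\ell$ has infinite-dimensional kernel on $A(\overline{\mathbb Q})_{\mathbb Q}\otimes_{\mathbb E}\Phi$.

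Choose a basis $\beta_1,\dots,\beta_m$ of $\Phi$ over $\theta(\mathbb E)$. It identifies the last space with $A^m(\overline{\mathbb Q})_{\mathbb Q}$, and identifies $\ell$ with $\lambda'\circ\log$, where $\lambda'(z)=\sum\beta_j\lambda(z_j)$.

Every nonzero abelian subvariety of $A^m$ contains the image of a nonzero homomorphism $(a_j):A\to A^m$. The pullback of $\lambda'$ along it is $(\sum\beta_j\theta(a_j))\lambda\ne0$. So Lemma 6.1 applies and gives a contradiction. This proves (1).

For (2), an open subgroup of $\mathrm{Gal}(F_\infty/F)$, with fixed field $F'$, acts trivially on $A(F_\infty)_{\mathbb Q}$. Since $\mathbb E$ is totally real, $A$ is not of CM type. By Zarhin [Z1], $A(F^{\rm ab})_{\rm tors}$ is then finite, say of order $n$. Thus $nA(F_\infty)\subset A(F')$, and the Mordell–Weil theorem finishes the proof. ∎

## 8. Proofs of the corollaries

Suppose $A$ has good reduction of $p$-rank at least $g-1$ at all places above $p$. For each non-ordinary $\tau$, let $W_\tau$ be the two-dimensional subquotient of $V_\tau$ of slope $1/2$. It is irreducible under every open subgroup of inertia, and its determinant is cyclotomic. Open subgroups of $G_{\mathbb Q_p}$ act on the multiplicative and étale pieces through abelian quotients.

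Let $\mathfrak h$ be the Lie algebra of the image of $G_{\mathbb Q_p}$. Since $[\mathfrak h,\mathfrak h]\subset\mathfrak g$, a Levi subalgebra of $\mathfrak h$ lies in $\mathfrak g$. If $\operatorname{End}_{\mathfrak h}W_\tau=\mathbb Q_p$, one simple factor $\mathfrak s$ of it maps isomorphically onto $\mathfrak{sl}(W_\tau)$.

Then (SL) holds for $\tau$ unless $\mathfrak s$ acts nontrivially on another $W_{\tau'}$. In that case $W_\tau\cong W_{\tau'}$ as $\mathfrak s$-modules. The other simple factors act trivially on both, and the radical acts by scalars, which agree because the determinants agree. We have proved:

> **(∗)** If $\operatorname{End}_{\mathfrak h}W_\tau=\mathbb Q_p$ and $W_\tau\not\cong W_{\tau'}$ as $\mathfrak h$-modules for all $\tau'\ne\tau$, then (SL) holds with its plane in $V_\tau\otimes\overline{\mathbb Q}_p$.

**Proof of Corollary B.** Suppose $\operatorname{End}_{\mathfrak h}W_u\neq\mathbb Q_p$. Then it is a quadratic field, on which $G_{\mathbb Q_p}$ acts through a character $\eta$ with $\eta^2=1$. If $\eta=1$, this field acts on the $\mathbb Q_p$-line $\mathrm{Fil}^0D_{\rm cris}(W_u)$, which is impossible. Otherwise $W_u\cong W_u\otimes\eta$, and $\eta$ is crystalline, hence unramified. This forces $a_u=0$, contrary to hypothesis.

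Suppose next that $W_u\cong W_{u'}$ as $\mathfrak h$-modules. The isomorphism is unique up to scalars, so the two $G_{\mathbb Q_p}$-representations differ by a character. Their adjoint representations are therefore isomorphic. Comparing traces of crystalline Frobenius gives $a_u^2/p-1=a_{u'}^2/p-1$, again contrary to hypothesis. Now apply (∗). ∎

**Proof of Corollary C.** Take $c=0$ if $p=2$, and $c=p$ otherwise. By Honda–Tate theory, $X^4+X^3+cX^2+pX+p^2$ is the Frobenius polynomial of an abelian surface $A_0/\mathbb F_p$. By [HMNR], an isogeny class of surfaces with nonnegative middle coefficient contains a principally polarised member. We take $A_0$ to be one.

The polynomial factors as $(X^2-aX+p)(X^2-a'X+p)$, where $a\in p\mathbb Z_p$ and $a'\in\mathbb Z_p^\times$ are conjugate quadratic irrationals. Thus $a^2/p$ is not an algebraic integer, and the ratio of the roots of the first factor is not a root of unity.

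Let $D_0$ be the slope $1/2$ part of the rational Dieudonné module. Every power of $\varphi$ has distinct eigenvalues on it. So its endomorphism algebra remains $\mathbb Q_p[\varphi]$ over every finite unramified extension.

Fix $u\mid p$ and put $k=F_u$. A lift of $A_0$ to $\mathcal O_k$ determines a Hodge line $x\in\mathbb P(D_0)(k)$. An $\mathfrak h$-linear map is equivariant for an open subgroup, and so gives a map of filtered $\varphi$-modules over a finite extension. Hence the conditions in (∗) among embeddings above $u$ can fail only in two ways:

* $x$ is an eigenline of $\varphi$;
* $\tau'(x)=\beta\tau(x)$ for some $\tau\neq\tau'$ and some $\beta\in\mathbb Q_p[\varphi]^\times/\mathbb Q_p^\times$.

In the second case, with $x$ not an eigenline, iterating a Galois element that takes $\tau$ to $\tau'$ shows that $\beta$ is torsion. There are finitely many such $\beta$. So the bad $x$ lie in a proper Zariski closed subset of $\mathrm{Res}_{k/\mathbb Q_p}\mathbb P^1$.

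By Grothendieck–Messing theory, the principally polarised lifts congruent modulo $p^2$ to a fixed lift are parametrised by an open subset of the Lagrangian Grassmannian over $k$. The map to $x$ is a submersion, since it is the restriction of an $\mathrm{SL}(D_0)$-equivariant map. So a nonempty open set of lifts has good $x$.

Jacobians form a Zariski dense open subset of the moduli of principally polarised surfaces. We thus get a nonempty open set of sextics over $F_u$ with good $x$. At the other places above $p$, lift a product of ordinary elliptic curves in the same way.

By (∗), all sextics in some congruence class modulo a power of $p$ satisfy (SL). By Hilbert irreducibility, a subset of relative density one has Galois group $S_6$. Their Jacobians are geometrically simple [Z2], so Theorem A applies. ∎

**Proof of Corollary D.** By Theorem A(1), $\mathrm{Gal}(F_\infty/F)$ acts on $A(F_\infty)_{\mathbb Q}$ through a group of dimension at most $d-1$. So only $O(p^{(d-1)n})$ characters occur in $A(FK_n)\otimes\overline{\mathbb Q}_p$.

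These characters have $p$-power order, so each twist of $T_pA$ by one of them has residual representation $A[p]$. Their multiplicities are therefore at most $\dim_{\mathbb F_p}H^1(G_{F,\Sigma},A[p])$, for a fixed finite set $\Sigma$. This proves the first assertion.

The inertia groups above $p$ generate an open subgroup of $\mathcal G$, by finiteness of the class number. Theorem A(2) gives the second assertion. ∎

**Supersingular examples.** Let $p$ be odd and split in an imaginary quadratic field $K$. Let $F/K$ have degree $5$, with both primes above $p$ inert. Let $E/F$ be an elliptic curve that reduces at both places to a curve defined over $\mathbb F_p$ with Frobenius polynomial $X^2+p$. Its Hodge lines are points $x,x'\in\mathbb P^1(\mathbb Q_{p^5})$. As the local lifts vary, these points fill an open set.

Since the square of Frobenius is scalar, any $\mathfrak h$-isomorphism between the $W_\tau$ is given by a matrix over $\mathbb Q_{p^2}$. Apply $\mathrm{Gal}(\mathbb Q_{p^{10}}/\mathbb Q_{p^2})$. If (∗) fails, a Möbius transformation either permutes the five conjugates of $x$ or of $x'$ without being the identity, or carries one set of five to the other. Neither happens for generic $5$-tuples.

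So (SL) holds above both primes of $K$ on a dense open set of lifts, and weak approximation gives such curves over $F$. For each of them, $\mathrm{Res}_{F/K}E$ has good supersingular reduction above $p$. By Corollary D, its group of points over the whole $\mathbb Z_p^2$-extension of $K$ is finitely generated.
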